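\documentclass[12pt,oneside]{article}

\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newcommand{\mR}{\mathbb R}
\newcommand{\mH}{\mathbb H}
\newcommand{\mB}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\bd}{\partial^\infty}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Claim}{Claim}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]

\title{Quasi-isometrically rigid Gromov--Thurston manifolds of every dimension and degree.}
\author{Claude}
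\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $n\geq 4$ we construct a closed hyperbolic $n$-manifold and a totally
geodesic submanifold of codimension two over which the cyclic branched covers of
all degrees $k\geq 2$ are rigid: every quasi-isometry between their universal
covers lies at bounded distance from an isometry. In particular there are closed
$n$-manifolds, with curvature arbitrarily close to $-1$, whose fundamental group
has finite index in its quasi-isometry group. The main tool is an energy
inequality for functions on the sphere at infinity, which we derive from
Liouville's theorem by homogenization.
\end{abstract}

\section{Introduction.}

\subsection{Basic definitions.}

The quasi-isometries of negatively curved symmetric spaces are well understood.
Those of real hyperbolic space are as plentiful as the quasiconformal maps of a
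sphere, while Pansu \cite{pa} showed that those of quaternionic hyperbolic space
stay close to isometries. Far less is known for other closed manifolds of negative
curvature. The simplest of these are the branched covers of Gromov and Thurston
\cite{gt}, whose curvature can be almost constant. We will show that they can
nevertheless be as rigid as possible. Throughout, $n\geq 4$ and $m=n-1$.

\begin{Def}
A {\it branching datum} $(N,H,V)$ consists of a closed, connected, oriented
hyperbolic $n$-manifold $N$, a closed two-sided totally geodesic hypersurface
$H\subset N$, and a compact codimension zero submanifold $V\subset H$ whose
boundary $\Sigma$ is totally geodesic and meets every component of $H$. We do not
ask that $H$, $V$ or $\Sigma$ be connected. For $k\geq 2$, the {\it
Gromov--Thurston manifold} $M_k$ is obtained by cutting $N$ along $V$ and gluing
$k$ copies of the result cyclically. We write $X_k$ for its universal cover.
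\end{Def}

We always give $M_k$ the metric pulled back from $N$. It has cone angle $2\pi k$
along $\Sigma$, so $X_k$ is CAT$(-1)$. By \cite{gt}, $M_k$ also has a smooth metric
of negative curvature, so $\bd X_k$ is homeomorphic to $S^m$. Given $k$ and
$\epsilon>0$, the smooth metric can be chosen with curvature in $[-1-\epsilon,-1]$
once the normal injectivity radius of $\Sigma$ is large enough.

\begin{Def}
A {\it book} is a component of the preimage of $H$ in $X_k$. A {\it chamber} is the
closure of a component of the complement of the books, and a {\it wall} is a
boundary component of a chamber. The components of the singular set are the {\it
bindings}. They cut the books into {\it pages}.
\end{Def}

All of these sets are locally convex, hence convex (see \cite{bh}, and
\cite[Section 2]{sv}). A chamber is isometric to a subset of $\mH^n$ bounded by
disjoint hyperplanes, and a wall is isometric to $\mH^m$. Along each binding $2k$
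pages meet, and each page lies in two walls. In the language of Lafont \cite{la},
a book is the universal cover of a simple, thick hyperbolic P-manifold.

\begin{Def}
For $p>m$, let $A_p(X_k)$ be the space of functions $u$ on $\bd X_k$ that have a
continuous extension $U$ to $X_k\cup\bd X_k$ with
$\int_{X_k}\Lip(U|_{B(x,1)})^p\,dx<\infty$. Given such a $u$ and a wall $S$, put
$$e(S)=\inf\int_S|\nabla h|^p,\qquad \cE(S)=\sum_{S'}e(S').$$
Here $h$ runs over the continuous, locally $W^{1,p}$ extensions of $u|_{\bd S}$ to
$S\cup\bd S$, and $S'$ runs over the walls other than $S$ in the book containing $S$.
\end{Def}

Modulo constants, $A_p(X_k)$ is the continuous first $\ell^p$-cohomology of $X_k$,
and boundary maps of quasi-isometries preserve it \cite{bk}. Taking $h=U|_S$ shows
that the sum of $e(S)$ over all walls is finite.

\subsection{Statement of results.}

\begin{Thm}[Quasi-isometries are isometries]\label{main}
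Let $N_0$ be a closed arithmetic hyperbolic manifold of simplest type and of
dimension $n\geq 4$, and let $\rho>0$. There is a branching datum $(N,H,V)$, with
$N$ a finite cover of $N_0$ and with $\Sigma$ of normal injectivity radius greater
than $\rho$, for which the following holds. For all $k,k'\geq 2$, every
quasi-isometry $X_k\rightarrow X_{k'}$ lies at bounded distance from a unique
isometry. In particular, the groups $\pi_1(M_k)$ are pairwise non-quasi-isometric.
\end{Thm}

The next two theorems concern the same manifolds $M_k$.

\begin{Thm}[Quasi-isometric rigidity]\label{qi}
The quasi-isometry group of $\pi_1(M_k)$ is $\Isom(X_k)$, and it contains
$\pi_1(M_k)$ with finite index. Any finitely generated group quasi-isometric to
$\pi_1(M_k)$ maps with finite kernel onto a finite index subgroup of $\Isom(X_k)$.
\end{Thm}

\begin{Thm}[Mostow rigidity]\label{mostow}
Every isomorphism between the fundamental groups of finite covers of $M_k$ and
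$M_{k'}$ is induced by an isometry. In particular, every automorphism of
$\pi_1(M_k)$ permutes the conjugacy classes of the subgroups carried by the
components of the branch locus.
\end{Thm}

\begin{Cor}\label{pinched}
For every $n\geq 4$ and $\epsilon>0$ there is a closed Riemannian $n$-manifold with
sectional curvature in $[-1-\epsilon,-1]$ whose fundamental group has finite index
in its quasi-isometry group.
\end{Cor}

At the end of \cite{la}, Lafont proposed to study Gromov--Thurston manifolds through
the P-manifolds inside them, and asked whether automorphisms of the fundamental group
respect the branch locus. Theorem \ref{mostow} answers this for our manifolds. The
obstacle to his proposal is that the topology of a sphere cannot detect branching.
We detect it analytically.

\begin{Thm}[Recognition of books]\label{books}
For the data of Theorem \ref{main}, the boundary map of any quasi-isometry
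$X_k\rightarrow X_{k'}$ induces a bijection between the limit sets of books.
\end{Thm}

The key to Theorem \ref{books} is an inequality, Theorem \ref{energy} below. It
says that, for $p$ slightly larger than $m$, the energy on one wall of a suitable
chamber is at most the energy in the books behind its other walls. Without
branching this is false for every $p>m$. Iterating the inequality forces the
functions in $A_p$ to be constant on large subsets of the boundary. On the other
hand, a chamber whose walls are extremely far apart carries non-constant functions.
We build $N$ from chambers on many different scales, and recognize them one scale
at a time.

The idea of separating the pieces of an amalgam by $\ell^p$-cohomology is due to
Bourdon \cite{bo} and Bourdon--Kleiner \cite{bk}. The latter used it to obtain
quasi-isometrically rigid groups with Sierpi\'nski carpet boundary. Our last step,
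in which isometries of chambers are glued together, follows \cite{la} and rests on
the rigidity of Schottky sets \cite{bkm}, \cite{fr}. The proof of Theorem
\ref{energy} borrows two devices from the theory of composites \cite{mi}: lower
bounds obtained from the Jacobian, and the insertion of dilute inclusions scale by
scale.

Rigidity of quasi-isometries is known for several families of hyperbolic groups
with low-dimensional boundary; see \cite{bp}, \cite{kk} and the survey \cite{kl}.
For negatively curved manifolds there are results on groups of quasi-isometries
with uniform constants, and on lattice envelopes \cite{mj}, \cite{bfs}. Sisto and
Viaggi \cite{sv} distinguish the homotopy types of Gromov--Thurston manifolds under
arithmetic conditions on the degrees, and point out how little is known about their
quasi-isometry classes. Ma \cite{ma} produces infinitely many quasi-isometry classes
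of aspherical $4$-manifolds with hyperbolic fundamental group. We stress that our
branching data are specially constructed, and that we do not prove rigidity for
every Gromov--Thurston manifold.

Section 2 builds the manifolds and Section 3 proves the energy inequality. Theorem
\ref{books} is proved in Section 4, and the rigidity theorems in Section 5. Section
6 lists what remains open.

\section{The manifolds.}

\subsection{Congruence subgroups.}

We may assume that $\pi_1(N_0)$ is commensurable with $SO_0(f,\mathcal O)$. Here
$\mathcal O$ is the ring of integers of a totally real field, and $f$ is a diagonal
form over $\mathcal O$ of signature $(n,1)$ whose other Galois conjugates are
definite. The field is not $\mathbb Q$, because $N_0$ is compact and $n\geq4$. Let
$G=\Isom^+(\mH^n)$, and let $\Gamma(q)\subset G$ be the principal congruence subgroup
of level $q\in\mathbb N$. Let $P$ and $P'$ be the hyperplanes orthogonal to two
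different spacelike basis vectors.

\begin{Lem}\label{apart}
Let $q\geq 6$ and $\gamma\in\Gamma(q)$. Either $\gamma$ preserves $P$ and both of its
sides, or $\cosh d(P,\gamma P)\geq q^2/2-1$. The same holds for $P'$.
\end{Lem}

\begin{proof}
If $v$ is the basis vector orthogonal to $P$, then $f(\gamma v,v)/f(v,v)=1+qx$ with
$x\in\mathcal O$. We apply the Cauchy--Schwarz inequality to the definite conjugates
of $f$. If $x=0$ it gives $\gamma v=v$. Otherwise it shows that the other conjugates
of $x$ have absolute value at most $2/q$. The norm of $x$ is a non-zero integer, so
$|x|\geq q/2$.
\end{proof}

Fix $q_*\geq 20$ so large that $\Gamma_*=\Gamma(q_*)$ is torsion-free, and that
distinct members of $\Gamma_*P$, or of $\Gamma_*P'$, are more than $2\rho+10$ apart.
From now on all levels are multiples of $q_*$. Let $\Lambda$ be the stabilizer of
$P$ in $\Gamma_*$, so that $H_*=\Lambda\backslash P$ is a closed two-sided
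hypersurface in $N_*=\Gamma_*\backslash\mH^n$.

The non-empty intersections of a member of $\Gamma_*P$ with the members of
$\Gamma_*P'$ will be called its bindings, and the pieces into which they cut it its
pages. Each page is the universal cover of a compact hyperbolic manifold with
non-empty totally geodesic boundary, so it is the convex hull of its bindings. The
complementary regions of $\Gamma_*P'$ can be painted alternately black and white.
Let $\Gamma_*'\subset\Gamma_*$ be the subgroup of index at most two that preserves
the paint.

\subsection{Gluing.}\label{gluing}

The construction depends on parameters, which will be chosen in Section 4. The first
two are a level $q_0$ and a multiple $q'$ of $q_0$. The family $\Gamma(q_0)P$ splits
into finitely many $\Gamma(q')$-orbits, which we call {\it colors} and number
$1,\ldots,L$. The remaining parameters are levels $q_1,\ldots,q_L$.

Let $\Gamma_\infty=\Gamma_*'\cap\Gamma(q'q_1\cdots q_L)$. For $0\leq j\leq L$, let
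$Z_j$ be the result of cutting $\Gamma_\infty\backslash\mH^n$ along the image of
$\Gamma(q_j)P$. Since $\Gamma_\infty$ is normal in $\Gamma_*$, all boundary
components of all the $Z_j$ are isomorphic as coverings of $H_*$. In each $Z_j$, half
of them face each side of $H_*$, and in $Z_0$ this is true for each color separately.

We can therefore take suitable numbers of copies of $Z_0,\ldots,Z_L$, and pair the
boundary components of color $j$ in the copies of $Z_0$ with the oppositely facing
boundary components in the copies of $Z_j$. Gluing by isomorphisms of coverings
gives a finite cover of $N_*$. Let $N$ be one of its components, and let $H\subset N$
be the locus of the gluing. In each component of $H$ the pages can be painted
alternately black and white, and we let $V$ be the union of the black ones. Passing
to a further finite cover, which does not change $X_k$, we arrange that $N$ covers
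$N_0$. The normal injectivity radius of $\Sigma=\partial V$ exceeds $\rho$.

A chamber of $X_k$ that lies over a copy of $Z_j$ has {\it type} $j$ and {\it level}
$q_j$. It maps isometrically onto the closure of a complementary region of a
$\Gamma_*$-translate of $\Gamma(q_j)P$. Each book, together with its walls, has a
color $j$, and the chambers around its bindings alternate between the types $0$
and $j$.

Since $X_k$ is simply connected, the graph whose vertices are the chambers and the
books, and whose edges are the walls, is a tree. A neighborhood of a book is the
simply connected cover of a neighborhood of $P$ branched to order $k$ along every
binding. We can describe it by the basic construction for reflection groups
\cite{da}. For $2\leq k\leq\infty$, let $\mathsf C_k$ be the Coxeter group with one
generator $\sigma_Q$ for each page $Q$ of $P$, in which $\sigma_Q\sigma_{Q'}$ has
order $k$ if $Q$ and $Q'$ are adjacent, and infinite order otherwise. Every book of
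$X_k$ is isometric to
$$K_k=(\mathsf C_k\times P)/\sim,\qquad (w,x)\sim(w\sigma_Q,x)\ \text{ for }x\in Q.$$
The walls are the sets $\{w\}\times P$, and any given wall can be taken to be
$\{1\}\times P$.

\subsection{The distribution of the walls.}

We use the upper half-space model, with boundary $\mR^m\cup\{\infty\}$, in which $P$
is the hemisphere over the open unit ball $\mB$. A ball $D\subset\mR^m$ has center
$c_D$, radius $r_D$ and volume $|D|$, and $tD$ is the concentric ball of radius
$tr_D$. Nearest point projection identifies $D$ conformally with the hemisphere over
it. In particular $P$ is identified with $\mB$, with the metric $|dy|/\omega(y)$,
where $\omega(y)=(1-|y|^2)/2$. The stabilizer $G_P$ of $P$ in $G$ is the full
isometry group of this metric. Let $\cT=G_P/\Lambda$, a compact space, with its
invariant probability measure.

Fix $g\in G$ and a level $q$. A {\it lattice ball} is an open ball $D\subset\mR^m$
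whose hemisphere is $g\gamma P$ for some $\gamma\in\Gamma(q)$. We can write $g\gamma$
as an element $\tau\in G_P$ followed by the map $y\mapsto c_D+r_Dy$. The {\it
pattern} of $D$ is $\tau_D=\tau\Lambda\in\cT$. It records the position of the
bindings over $D$.

If the hemispheres over $D$ and $D'$ are at hyperbolic distance $d>0$, the formula
for the inversive distance gives
\begin{equation}\label{sep}
\dist(\partial D,\partial D')\geq\kappa\min(r_D,r_{D'}),\qquad \kappa=\sqrt{\cosh d}-1.
\end{equation}
For distinct lattice balls we may take $\kappa=q/2$, by Lemma \ref{apart}. In any
family of balls satisfying (\ref{sep}) with $\kappa\geq10$, those of radius in
$[r/2,r]$ have centers at least $\kappa r/2$ apart. So for $r\leq1$ and any unit
ball $B$,
\begin{equation}\label{pack}
\sum_{c_D\in B,\ r/2\leq r_D\leq r}|D|\leq C(r^m+\kappa^{-m}).
\end{equation}

\begin{Lem}\label{count}
There is a constant $c_1$ with the following property. Put $r_1=q^{-c_1}$. For each
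$\delta>0$ there are numbers $r_0=r_0(q,\delta)\in(0,r_1)$ such that, for every
continuous function $F$ on $\cT$,
$$\sum_{c_D\in B,\ r_0\leq r_D\leq r_1}|D|\,F(\tau_D)\longrightarrow
\delta\,|B|\int_{\cT}F\qquad(q\rightarrow\infty).$$
The sum is over lattice balls, and the convergence is uniform in $g$ and in the unit
ball $B$.
\end{Lem}

\begin{proof}
By Burger--Sarnak \cite{bs}, the representations $L^2_0(G/\Gamma(q))$ are isolated
from the trivial representation, uniformly in $q$. Their smooth matrix coefficients
therefore decay at a uniform exponential rate. The thickening argument of
\cite[Section 2.4]{km} converts this decay into equidistribution of horospheres. The
level enters only through the volume of $G/\Gamma(q)$, which is polynomially bounded
in $q$. Thus, writing $z_{t,x}(y)=e^t(y-x)$, there are $c_2,c_3,l>0$ such that
$$\Big|\int\psi(x)\Psi(z_{t,x}g\Gamma(q))\,dx-\int\psi\int\Psi\Big|
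\leq C_\psi\, q^{c_2}e^{-c_3t}\|\Psi\|_{C^l}$$
for $t\geq0$, $\psi\in C_c^\infty(\mR^m)$ and $\Psi\in C^\infty(G/\Gamma(q))$. Here
$\int\Psi$ is the mean of $\Psi$, and we may assume $c_3\leq1$.

It suffices to treat smooth $F$, with the indicator function of $B$ replaced by a
smooth $\psi$. In the coordinates $(c,r,\tau)$ used above, Haar measure on
$G/\Lambda$ is $r^{-m-1}dc\,dr\,d\tau$. Take bump functions $\chi_1$ on $\mR^m$ and
$\chi_2$ on $\mR$, of integral one, and put
$$\varphi(c,r,\tau)=|\mB|\,r^m\chi_1(c)\chi_2(\log r)F(\tau),\qquad
\Psi(g\Gamma(q))=\sum_{\gamma}\varphi(g\gamma\Lambda),$$
where $\gamma$ runs over $\Gamma(q)/(\Lambda\cap\Gamma(q))$. By Lemma \ref{apart},
$\|\Psi\|_{C^l}$ is bounded independently of $q$. Unfolding gives
$\int\Psi=\nu_q\int F$, where $\nu_q>0$ depends only on $q$. We obtain
$$\sum_D|D|\,\chi_2(t+\log r_D)\psi(c_D)F(\tau_D)
=\nu_q\int\psi\int F+O(q^{c_2}e^{-c_3t}).$$
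Choose $c_1>c_2/c_3$, put $r_0=r_1e^{-\delta/\nu_q}$, and integrate over
$-\log r_1\leq t\leq-\log r_0$. The integrated error tends to zero. By (\ref{pack}),
so does the contribution of the balls whose radius is comparable to $r_0$ or to $r_1$.
\end{proof}

\section{The energy inequality.}

This section is devoted to the following result. Its constants depend neither on
$k$ nor on the other parameters of the construction.

\begin{Thm}[Energy inequality]\label{energy}
For every sufficiently large level $q$ there are $p(q)>m$ and $\Delta(q)>0$ with the
following property. Let $W\subset X_k$ be a chamber of level $q$, let
$m<p\leq p(q)$, and let $u\in A_p(X_k)$. Suppose that some walls of $W$, pairwise at
distance at least $\Delta(q)$, have been declared {\rm cut}. Then for every wall
$S_0$ of $W$,
$$e(S_0)\leq\sum_S\cE(S),$$
where $S$ runs over the uncut walls of $W$ other than $S_0$. Moreover, if $e(S)=0$
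for every wall $S$ of $W$, then $u$ is constant on $\bd W$.
\end{Thm}

One can picture $\bd W$ as a ball with round holes, each hole being filled by a
book. We first show that a book conducts better than the Euclidean ball it replaces,
on average over the direction of the current. We then add up these gains over all
the holes.

\subsection{Functions on a book.}

We will use the Poincar\'e inequality
\begin{equation}\label{hardy}
\|\varphi\|_t\leq t\|\nabla\varphi\|_t\qquad(\varphi\in W^{1,t}(\mH^j),\ j\geq2,\ t\geq1).
\end{equation}
Bindings have dimension $m-1\geq2$. So, with a larger constant, (\ref{hardy}) also
holds on the $1$-neighborhood $\ell^+\subset P$ of a binding $\ell$.

A function on $K_k$ is a family $U=(U_w)_{w\in\mathsf C_k}$ of locally Sobolev
functions on $P$ with $U_w=U_{w\sigma_Q}$ on $Q$. Let $m<p\leq m+1$, and suppose that
$U$ has finite energy, meaning that $\sum_w\|\nabla U_w\|_p^p<\infty$. Let $h_w$
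minimize $\|\nabla h\|_p$ in $U_w+W^{1,p}(P)$, and put
$$\cE=\sum_{w\neq1}\|\nabla h_w\|_p^p.$$
Since $p>m$, functions in $W^{1,p}(P)$ tend to zero at infinity. Conversely, a
function that tends to zero and has gradient in $L^p$ lies in $W^{1,p}(P)$, by
(\ref{hardy}) applied to its truncations. So if $U$ comes from some $u\in A_p(X_k)$,
the $h_w$ realize the infima $e(\{w\}\times P)$, and $\cE=\cE(\{1\}\times P)$. In
particular $e(S)=0$ exactly when $u$ is constant on $\bd S$.

The $h_w$ need not agree on common pages. The next lemma repairs this.

\begin{Lem}\label{extend}
Let $k<\infty$. There is a function $\tilde U$ on $K_k$ with
$\tilde U_w-h_w\in W^{1,p}(P)$ for all $w$, and
$\sum_w\|\nabla\tilde U_w\|_p^p\leq C\cE$. The constant depends only on $m$. In
particular $\|\nabla h_1\|_p^p\leq C\cE$.
\end{Lem}

\begin{proof}
For each page of $K_k$, choose a wall $w\neq1$ containing it. For each binding of
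$K_k$, lying over $\ell\subset P$ say, choose among the walls other than $1$ that
contain it a wall $w'$ for which $\|\nabla h_{w'}\|_{L^p(\ell^+)}$ is smallest. On a
page with chosen wall $w$, define
$$\tilde U=h_w+\sum_\ell\max\{0,1-d(\cdot,\ell)\}\,(h_{w'}-h_w),$$
the sum being over the bindings of the page. These formulas agree along the bindings.

The function $U_{w'}-U_w$ vanishes on $\ell$ and has gradient in $L^p$. So it lies in
$L^p(\ell^+)$, and hence so does $h_{w'}-h_w$. By (\ref{hardy}) and the choice of $w'$,
$$\|h_{w'}-h_w\|_{W^{1,p}(\ell^+)}\leq C\|\nabla h_w\|_{L^p(\ell^+)}.$$
Each pair $(w,\ell)$ arises from at most two pages, so summing gives the energy
bound. We also have $\sum_w\|h_w-U_w\|_p^p<\infty$, by (\ref{hardy}). Hence
$\tilde U-U\in L^p(K_k)$, and $\tilde U_w-h_w\in W^{1,p}(P)$ for every $w$.
\end{proof}

\subsection{The gain from one book.}

For $t>1$ and $\xi\in\mR^m$, put
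$$\Phi_t(\xi)=\tfrac1t|\xi|^t+1-\tfrac1t-\xi_1.$$
This function is non-negative, convex in $\xi$, and non-decreasing in $t$.

\begin{Def}
Let $0<\eps<1/10$. An {\it $\eps$-configuration} of degree $k<\infty$ and pattern
$\tau\in G_P$ consists of an exponent $p\in(m,m+\eps]$, a function of finite energy
on $K_k$, and a function $v\in W^{1,m-\eps}(\eps^{-1}\mB)$ that equals
$h_1\circ\tau^{-1}$ on $\mB$. Its {\it excess} is
$$\cX=\int_{\eps^{-1}\mB-\mB}\Phi_{m-\eps}(\nabla v)+\frac{1-\eps}{p}\,\cE
+\Big(1-\frac1p\Big)|\mB|-\int_{\mB}\partial_1v.$$
\end{Def}

The gradients and integrals of $v$ are Euclidean. Since $\Lambda$ acts on $K_k$
preserving the wall $1$, the possible excesses depend only on the image of $\tau$ in
$\cT$.

\begin{Prop}\label{cell}
There are an $\eps>0$ and finitely many continuous functions $F:\cT\rightarrow\mR$
of positive mean with the following property. For each $k\geq2$, one of these
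functions satisfies $\cX\geq F(\tau)|\mB|$ for all $\eps$-configurations of degree
$k$ and any pattern $\tau$.
\end{Prop}

\begin{proof}
Lemma \ref{extend} and H\"older's inequality give
$\|\nabla v\|_{L^2(\mB)}\leq C\cE^{1/p}$. Therefore
\begin{equation}\label{coercive}
\cX\geq\int_{\eps^{-1}\mB-\mB}\Phi_{m-\eps}(\nabla v)+C^{-1}\cE-C.
\end{equation}
For $k$ in the compact space $\{2,3,\ldots,\infty\}$ and $\tau\in\cT$, let
$F_*(k,\tau)$ be the lower limit of the excess as $\eps\rightarrow0$ and as the
degree and pattern tend to $k$ and $\tau$. This function is lower semicontinuous and
bounded below. Let $\varrho_i\in SO(m)$ take the $i$-th basis vector to the first.
We will show that
\begin{equation}\label{positive}
\sum_{i=1}^mF_*(k,\varrho_i\tau)>0.
\end{equation}
It follows that $F_*(k,\cdot)$ has positive mean, so there is a continuous $F$ of
positive mean with $F|\mB|<F_*(k,\cdot)$. By compactness of $\cT$, this $F$ works for
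all small $\eps$ and all degrees in a neighborhood of $k$. Finitely many such
neighborhoods cover, and the proposition follows.

To prove (\ref{positive}) we may assume that its terms are finite. For each $i$,
take a sequence of configurations realizing the $i$-th term, and compose the
functions $v$ with $\varrho_i$. The patterns now tend to $\tau$, and $\partial_1$ has
become $\partial_i$. We use $\tau$ to identify $P$ with $\mB$. If $k=\infty$, we
pull the families $(h_w)$ and $(\tilde U_w)$ back to $\mathsf C_\infty$. This is
harmless, because any finite subset of $\mathsf C_\infty$ injects into
$\mathsf C_{k'}$ for all large $k'$.

After subtracting constants, (\ref{hardy}), (\ref{coercive}) and Lemma \ref{extend}
allow us to pass to local weak limits, in $W^{1,2}$ for $v$ and in $W^{1,m}$ for
$h_w$ and $\tilde U_w$. We assemble the $m$ limits into $\mR^m$-valued maps: a map
$f$ on $\mR^m$, and maps on $P$ that we again call $h_w$ and $\tilde U_w$. They have
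the following properties:
\begin{itemize}
\item $\tilde U$ is a function on $K_k$, and
$\sum_w(\|\nabla\tilde U_w\|_m^m+\|\nabla h_w\|_m^m)<\infty$;
\item $\tilde U_w-h_w\in W^{1,m}(P)$, and $f=h_1$ on $\mB$;
\item the left side of (\ref{positive}) is at least
\begin{multline*}
\Theta=\int_{\mR^m-\mB}\big(\mathsf N(Df)-\operatorname{tr}Df+m-1\big)\\
+\sum_{w\neq1}\int_{\mB}\mathsf N(Dh_w)
+\int_{\mB}\big(m-1-\operatorname{tr}Df\big).
\end{multline*}
\end{itemize}
Here $\mathsf N(Df)=\frac1m\sum_i|\nabla f^i|^m$. The last property follows from weak
lower semicontinuity, the monotonicity of $\Phi_t$ in $t$, and the conformal
invariance of the $m$-energy.

We now use two identities for the Jacobian. The function $\Phi_m(\xi)$ is at least
a constant multiple of $|\xi-\mathbf e_1|^2+|\xi-\mathbf e_1|^m$, so
$Df-I\in L^2\cap L^m(\mR^m)$. Each minor of $Df-I$ of order between $2$ and $m$ is
therefore integrable, with integral zero. This gives
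$$\int_{\mR^m}\big(\det Df-\operatorname{tr}Df+m-1\big)=0.$$
Next, let $\sgn:\mathsf C_k\rightarrow\{\pm1\}$ send every generator to $-1$.
Compactly supported functions are dense in $W^{1,m}(P)$, so $h_w$ and $\tilde U_w$
have the same total Jacobian. Each page of $K_k$ lies in two walls of opposite sign.
By absolute convergence,
$$\sum_w\sgn(w)\int_{\mB}\det Dh_w=\sum_w\sgn(w)\int_{\mB}\det D\tilde U_w=0.$$
Together the two identities yield
$$\Theta=\int_{\mR^m-\mB}\big(\mathsf N(Df)-\det Df\big)
+\sum_{w\neq1}\int_{\mB}\big(\mathsf N(Dh_w)+\sgn(w)\det Dh_w\big).$$
By Hadamard's inequality, $\mathsf N\geq|\det|$, with equality only for multiples of
orthogonal matrices. Hence $\Theta\geq0$.

Suppose that $\Theta=0$. Then $f$ is weakly conformal outside $\mB$, and each $h_w$
with $w\neq1$ is weakly conformal, in each case with a Jacobian of constant sign.
As $m\geq3$, Liouville's theorem for $W^{1,m}_{loc}$ maps \cite[Chapter 5]{im} says
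that each of these maps is constant or M\"obius. Since $Df-I\in L^2$, the map $f$ is
a translation outside $\mB$, which we may take to be the identity. Then
$h_1-\mathrm{id}\in W^{1,m}_0(\mB)$, and by (\ref{hardy}) this difference lies in
$L^m$ for the hyperbolic volume.

Now let $Q$ be a page. Comparing both maps with $\tilde U$ shows that
$h_{\sigma_Q}-h_1\in L^m(Q)$, so $h_{\sigma_Q}-\mathrm{id}\in L^m(Q)$. A M\"obius map
of finite energy is continuous on $\overline{\mB}$, so $h_{\sigma_Q}$ fixes $\bd Q$
pointwise. This set lies in no proper subsphere of $\partial\mB$. Thus
$h_{\sigma_Q}$ fixes $\partial\mB$ pointwise, and
$\int_{\mB}\mathsf N(Dh_{\sigma_Q})\geq|\mB|$. But $k\geq2$, so the $\sigma_Q$ are
infinitely many distinct elements of $\mathsf C_k$. This contradicts the finiteness
of the total energy, and proves (\ref{positive}).
\end{proof}

\subsection{Filling the holes.}

We now begin the proof of Theorem \ref{energy}. Fix $\eps$ and the functions $F$
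given by Proposition \ref{cell}, and put
$$R=1/\eps,\qquad s=m-\eps,\qquad a=m-\eps/2,\qquad b=m-\eps/4,\qquad \eta=1/\log q.$$
Constants $C$ depend only on $m$, $\eps$ and the functions $F$. We write $o(1)$ for
a quantity that tends to zero as $q\rightarrow\infty$, uniformly in all other data,
provided that $p(q)-m\leq\eps$ is chosen small enough and $\Delta(q)$ large enough.

Place $W$ in the upper half-space so that $S_0$ is the unit hemisphere and $Z=\bd W$
lies in $\overline{\mB}$. The other walls of $W$ are the hemispheres over the {\it
holes}, which are the maximal lattice balls properly contained in $\mB$. A hole is
cut if its wall is. Let $d(y)=\dist(y,Z)$. The hyperbolic $p$-energy of a function
$h$ on a hole $D$ is comparable to $\int_D|\nabla h|^pd^{\,p-m}$.

Every point of $W$ is within a bounded distance of a wall, the bound depending only
on $q$. So $Z$ is uniformly porous, and there are $C_q,\kappa_q>0$ such that every
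ball $B$ of radius $r$ satisfies
\begin{equation}\label{porous}
|\{y\in B:d(y)<\sigma r\}|\leq C_q\sigma^{\kappa_q}|B|\qquad(0<\sigma<1).
\end{equation}
In particular $Z$ has measure zero. If $p(q)-m$ is small, then $\beta=b(p-m)/(p-b)$
satisfies $\int_Bd^{-\beta}\leq2|B|$ for all unit balls $B$. H\"older's inequality
then gives
\begin{equation}\label{holder}
\int_E|\nabla h|^b\leq C\Big(\int_E|\nabla h|^pd^{\,p-m}\Big)^{b/p}
\qquad(\operatorname{diam}E\leq4).
\end{equation}
This remains true after any rescaling of $\mR^m$.

We extend $u|_Z$ to a function $\hat u$ on $\overline{\mB}$. On an uncut hole with
wall $S$, we use the function realizing $e(S)$. On a cut hole $D$, we use the
extension of $u|_{\partial D}$ that minimizes the Euclidean integral
$\int_D|\nabla\hat u|^a$.

\begin{Lem}\label{sobolev}
The function $u|_Z$ has a continuous extension $u^0\in W^{1,b}(\mB)$. The function
$\hat u$ lies in $W^{1,a}(\mB)$, and tends to $u$ at every point of $\partial\mB$.
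\end{Lem}

\begin{proof}
Let $U$ be an extension of $u$ as in the definition of $A_p$, and let $\pi$ be the
nearest point projection from $\mH^n$ to $W$. As $\sigma\rightarrow0$, the functions
$u^\sigma(y)=U(\pi(y,\sigma))$ converge uniformly on $\overline{\mB}$ to an extension
$u^0$ of $u|_Z$. Put $d_\sigma=\max(d,\sigma)$. The point $\pi(y,\sigma)$ is at
bounded distance from $(y,d_\sigma(y))$, and its derivative in $y$ has size at most
$C/d_\sigma(y)$. The set of $y$ for which $(y,d_\sigma(y))$ lies in a given
hyperbolic unit ball has bounded measure for $d_\sigma^{-m}dy$. Therefore
$$\int_{\mB}|\nabla u^\sigma|^pd_\sigma^{\,p-m}\leq C\int_{X_k}\Lip(U|_{B(x,1)})^p\,dx.$$
By (\ref{holder}), the $u^\sigma$ are bounded in $W^{1,b}(\mB)$, and so
$u^0\in W^{1,b}(\mB)$.

On each hole $D$ we have $\hat u-u^0\in W_0^{1,a}(D)$. The integrals
$\int_D|\nabla\hat u|^a$ have finite sum, by (\ref{holder}) for the uncut holes and
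by minimality for the cut ones. Hence $\hat u\in W^{1,a}(\mB)$. The last assertion
follows from the maximum principle on each hole, since by (\ref{sep}) the holes near
$\partial\mB$ are small.
\end{proof}

This already proves the last statement of Theorem \ref{energy}. Indeed, if all the
$e(S)$ vanish and we cut no wall, then $\nabla\hat u=0$ almost everywhere. So $u$
takes a single value on the boundaries of the holes, and these are dense in $Z$.

\subsection{Adding up the gains.}

We now regard $\cE$ as the measure on $\mB$ that gives mass $\cE(S)$ to the center
of each uncut hole, $S$ being the wall of that hole. Our goal is the inequality
$e(S_0)\leq\cE(\mB)$. Call a ball $B$ of radius $r$ {\it good} if $2B\subset\mB$ and
every hole meeting $2B$ has radius at most $\eta^2r$. Write $B^+=(1+\eta)B$. We
proceed in three steps. In each of them we rescale $\mR^m$ so that the good ball
under discussion has radius one. This does not change the energies.

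\begin{Claim}\label{crude}
Every good ball $B$ of radius $r$ satisfies
$$r^{p-m}|B|\big(\Avg_B|\nabla\hat u|^a\big)^{p/a}\leq C\,\cE(B^+).$$
\end{Claim}

\begin{proof}
Let $g_1$ equal $|\nabla\hat u|^a$ on the uncut holes centered in $B^+$, and zero
elsewhere. By (\ref{holder}) and the last assertion of Lemma \ref{extend},
$\|g_1\|_{b/a}\leq C\cE(B^+)^{a/p}$.

Let $\mathcal F$ be the smallest family of cut holes that contains those meeting $B$
and, along with each $D$, all the cut holes meeting $2D$. By (\ref{sep}), any other
hole meeting $3D$ has radius at most $4r_D/q$. So the balls $4D$, for
$D\in\mathcal F$, lie in $B^+$. Let $g_2$ equal the constant
$\Avg_D|\nabla\hat u|^a$ on each $D\in\mathcal F$, and zero elsewhere. Comparison
with $u^0$ shows that $g_2\in L^{b/a}$. For $D\in\mathcal F$, the Sobolev extension
theorem for an annulus and the minimality of $\hat u$ give
$$\int_Dg_2\leq C\int_{2D-D}|\nabla\hat u|^a\leq C\int_{3D-D}(g_1+g_2).$$

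We next bound the volume of the cut holes in $3D-D$. Those of radius at least
$\sigma r_D$ have total volume at most $C\kappa^{-m}\log(2/\sigma)|D|$ by
(\ref{sep}) and (\ref{pack}), where $\kappa\rightarrow\infty$ with $\Delta(q)$. The
smaller ones have total volume at most $CC_q\sigma^{\kappa_q}|D|$, by
(\ref{porous}). Choosing first $\sigma$ and then $\Delta(q)$, we make the sum
$o(1)|D|$.

Fix $1<\alpha<b/a$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator.
H\"older's inequality now gives the pointwise bound
$$g_2\leq C\mathcal Mg_1+o(1)\,(\mathcal Mg_2^\alpha)^{1/\alpha}.$$
We take norms in $L^{b/a}$ and absorb the last term, obtaining
$\|g_2\|_{b/a}\leq C\|g_1\|_{b/a}$. Since
$\int_B|\nabla\hat u|^a\leq\int_{B^+}(g_1+g_2)$, the claim follows.
\end{proof}

The second step selects well separated holes whose total gain is positive.

\begin{Claim}\label{select}
There are constants $\delta,c_0>0$ such that the following holds for large $q$, with
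$r_0=r_0(q,\delta)$. Every good unit ball $B$ contains a finite family $\cD$ of uncut
holes of radius at least $r_0$, with these properties:
\begin{itemize}
\item The balls $RD$, for $D\in\cD$, are disjoint and contained in $B$.
\item Each of our functions $F$ satisfies $\sum_{D\in\cD}|D|F(\tau_D)\geq c_0$.
\item Give the region $\Omega_D=RD-\overline D$ the scale $\eta r_D$, and give the
region $\Omega_0=B-\bigcup_{\cD}\overline{RD}$ the scale $\eta r_0$. For a region
$\Omega$ of scale $r$, let $\Omega'$ be the set of $x$ such that
$B(x,4r)\subset\Omega$ and $B(x,r)$ is good. Then $\sum_\Omega|\Omega-\Omega'|=o(1)$.
\end{itemize}
\end{Claim}

\begin{proof}
There are $O(\log q)$ dyadic scales between $r_1$ and $\eta^2$. So by (\ref{pack}),
the lattice balls with center in a unit ball and radius in $[r_1,\eta^2]$ have total
volume $o(1)$. Together with Lemma \ref{count}, this shows that any ball $B'$ of
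radius $r'$ satisfies
\begin{equation}\label{upper}
\sum_{c_D\in B',\ r_0r'\leq r_D\leq\eta^2r'}|D|\leq(\delta+o(1))|B'|.
\end{equation}

Let $\cL$ be the set of lattice balls that meet $2B$ and have radius in
$[r_0,\eta^2]$. Its total volume is at most $C\delta+o(1)$. Call $D\in\cL$ {\it
leading} if $RD$ misses $RD'$ for every other $D'\in\cL$ with $r_{D'}\geq r_D$. Since
$B$ is good, leading balls are holes. If $RD$ does meet such an $RD'$, then
$r_D\leq Cr_{D'}/q$ by (\ref{sep}). This has two consequences. Applying
(\ref{upper}) to the balls $2RD'$, we see that the non-leading balls have total
volume at most $C\delta^2+o(1)$. Also, passing repeatedly from $D$ to $D'$, we see
that for every $D\in\cL$ there is a leading $D''$ with $2D\subset(R+\eta)D''$.

Let $\cD$ consist of the uncut leading balls with $r_D\leq r_1$ and $RD\subset B$.
Call any other leading ball {\it rejected} if $(R+\eta)D$ meets $B$. The rejected
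balls have total volume $o(1)$. For those of radius greater than $r_1$, we saw this
above. For the cut ones of radius in $[r_0,r_1]$, it follows from (\ref{pack}) once
$\Delta(q)$ is large. The rest are disjoint and lie within $Cr_1$ of $\partial B$.
Lemma \ref{count} now gives
$$\sum_{D\in\cD}|D|F(\tau_D)\geq\delta|B|\int_{\cT}F-C\delta^2-o(1),$$
and the second property holds if we fix $\delta$ small enough.

It remains to check the third. The points that lie within four times the scale of
the boundary of their region have total volume $O(\eta)$. By (\ref{sep}), a hole
meeting $\Omega_D$ has radius at most $Cr_D/q\leq\eta^3r_D$, so all other points of
$\Omega_D$ belong to $\Omega_D'$. Any other point $x$ of $\Omega_0-\Omega_0'$ is
within $2\eta r_0$ of a hole $D$ with $r_D>\eta^3r_0$. If $r_D\geq r_0$, then
$x\in2D$. So $x$ lies in $(R+\eta)D''$ with $D''$ rejected, or in $(R+\eta)D''-RD''$
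with $D''\in\cD$. These sets have total volume $o(1)$. If $r_D<r_0$, then
$x\in3\eta^{-2}D$. By (\ref{pack}) these sets have total volume at most
$C\eta^{-2m}(r_0^m+q^{-m}\log(1/\eta))=o(1)$.
\end{proof}

\begin{Claim}\label{gain}
For large $q$, every good ball $B$ of radius $r$ satisfies
\begin{equation}\label{best}
\lambda\,r^{p-m}|B|\,\big|\Avg_B\nabla\hat u\big|^p\leq\cE(B^+)
\end{equation}
with $\lambda=1+\eps$.
\end{Claim}

\begin{proof}
Let $\lambda\leq1+\eps$ be the largest number for which (\ref{best}) holds for all
good balls. It is positive by Claim \ref{crude}. We will show that (\ref{best}) also
holds with a strictly larger constant, which forces $\lambda=1+\eps$.

Take a good ball $B$. After a similarity, $B$ has radius one and
$\Avg_B\nabla\hat u$ is a non-negative multiple of $\mathbf e_1$. If $\cE(B^+)=0$,
this average vanishes by Claim \ref{crude}. Otherwise put $\mu=\cE/\lambda$, and
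multiply $u$ by a positive constant so that $\mu(B^+)=|B|$. Then
$\|\nabla\hat u\|_{L^a(B)}\leq C$. It suffices to prove that
\begin{equation}\label{goal}
\int_B\partial_1\hat u\leq|B|-c_0+o(1).
\end{equation}

We apply Claim \ref{select}, and we take $p(q)$ so close to $m$ that
$(\eta r_0)^{m-p}=1+o(1)$. Write $\hat u_r(x)=\Avg_{B(x,r)}\hat u$. If $\Omega$ is a
region of scale $r$, integrating (\ref{best}) over the balls $B(x,r)$ with
$x\in\Omega'$ gives
\begin{equation}\label{fubini}
\int_{\Omega'}|\nabla\hat u_r|^p\leq(1+o(1))\mu(\Omega).
\end{equation}

Consider first $\Omega_0$. The ball average of the indicator function of $\Omega_0'$
lies between $0$ and the indicator function of $\Omega_0$, and differs from the
latter by $o(1)$ in $L^1$. So by H\"older's inequality,
$\int_{\Omega_0}\partial_1\hat u=\int_{\Omega_0'}\partial_1\hat u_r+o(1)$. Young's
inequality and (\ref{fubini}) give
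\begin{equation}\label{outer}
\int_{\Omega_0}\partial_1\hat u\leq\frac{1+o(1)}p\,\mu(\Omega_0)
+\Big(1-\frac1p\Big)|\Omega_0|+o(1).
\end{equation}

Next let $D\in\cD$ and $r=\eta r_D$. Take a cutoff function $\zeta$ with
$|\nabla\zeta|\leq1/r$, equal to one on $\Omega_D'$, and supported in $\Omega_D$ at
distance at least $2r$ from its boundary. On $RD$, put
$v=\hat u+\zeta(\hat u_r-\hat u)$. Then
$$\int_{RD}\partial_1v=\int_{RD}\partial_1\hat u,\qquad
\|\nabla v\|_{L^a(\Omega_D)}\leq C\|\nabla\hat u\|_{L^a(\Omega_D)}.$$
The function $y\mapsto v(c_D+r_Dy)/r_D$, together with the function $U/r_D$ on the
book behind $D$, is an $\eps$-configuration of pattern $\tau_D$. Proposition
\ref{cell}, multiplied by $r_D^m$, reads
\begin{multline*}
\int_{RD}\partial_1\hat u\leq
\int_{\Omega_D}\Big(\frac{|\nabla v|^s}{s}+1-\frac1s\Big)
+\frac{1-\eps}p\,r_D^{m-p}\cE(D)\\
+\Big(1-\frac1p\Big)|D|-|D|F(\tau_D).
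\end{multline*}
Here $(1-\eps)\cE(D)\leq\mu(D)$, because $\lambda\leq1+\eps$. On $\Omega_D'$ we have
$v=\hat u_r$, so there we may raise $s$ to $p$ and use (\ref{fubini}). By H\"older's
inequality and $s<a$, the integrals over the sets $\Omega_D-\Omega_D'$ add up to
$o(1)$. Summing over $\cD$, we find
$$\sum_{\cD}\int_{RD}\partial_1\hat u\leq\frac{1+o(1)}p\sum_{\cD}\mu(RD)
+\Big(1-\frac1p\Big)\sum_{\cD}|RD|-c_0+o(1).$$
Adding (\ref{outer}) and using $\mu(B)\leq|B|$ gives (\ref{goal}).
\end{proof}

We can now finish the proof of Theorem \ref{energy}. For $x\in\mB$, let
$B_x=B(x,\eta\omega(x))$. By (\ref{sep}), a hole meeting $2B_x$ has radius at most
$6\omega(x)/q$, so $B_x$ is good. By Lemma \ref{sobolev}, the function
$h(x)=\Avg_{B_x}\hat u$ is a continuous extension of $u|_{\partial\mB}$. Since
$|\nabla\omega|\leq1$,
$$|\nabla h(x)|\leq\big|\Avg_{B_x}\nabla\hat u\big|+\eta\Avg_{B_x}|\nabla\hat u|.$$
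We have $\eta^{m-p}=1+o(1)$. So Claims \ref{crude} and \ref{gain}, followed by
Fubini's theorem, give
$$e(S_0)\leq\int_{\mB}|\nabla h|^p\omega^{p-m}
\leq\frac{1+o(1)}{1+\eps}\int_{\mB}\frac{\cE(B_x^+)}{|B_x|}\,dx
\leq\frac{1+o(1)}{1+\eps}\,\cE(\mB).$$
For large $q$ the right side is at most $\cE(\mB)$. \qed

\section{Recognizing the books.}

In this section we choose the parameters and prove Theorem \ref{books}. We write
$X=X_k$.

\subsection{Separation at infinity.}

A wall $S$ is an edge in the tree of chambers and books. It therefore divides $X$
into two closed sets that meet in $S$: a set $X_S^+$ containing the chamber of $S$,
and a set $X_S^-$ containing its book. Both are convex, because $S$ is. Put
$O_S=\bd X-\bd X_S^-$.

The nearest point projection onto a chamber $W$ extends continuously to
$X\cup\bd X$, and maps $X_S^-$ into $S$ for each wall $S$ of $W$. So the sets
$\bd X_S^-$, for the different walls of $W$, are disjoint. In particular, distinct
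books have disjoint limit sets.

\begin{Lem}\label{components}
Consider a subtree that contains every book incident to one of its chambers, and
let $Y$ be the union of its chambers and books. The components of $\bd X-\bd Y$ are
the sets $O_S$, where $S$ runs over the walls whose book is in the subtree and whose
chamber is not. The frontier of $O_S$ is $\bd S$.
\end{Lem}

\begin{proof}
By convexity, $\bd X_S^+\cap\bd X_S^-=\bd S$. So $\bd X-\bd S$ is the disjoint union
of two non-empty open sets, one of which is $O_S$. As $\bd S$ is an $(m-1)$-sphere in
an $m$-sphere, the Jordan--Brouwer theorem shows that $O_S$ is connected, with
frontier $\bd S$. Now $Y$ is the intersection of the sets $X_S^-$ for the walls in
the statement. A ray that starts in $Y$ either stays in $Y$, or leaves exactly one of
these sets and never returns to it. Hence the $O_S$ partition $\bd X-\bd Y$.
\end{proof}

We record two more observations. First, suppose that a closed convex set is a union
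of walls and chambers. Then the union of their limit sets is dense in its limit set,
since each of its points is at bounded distance from a line in one of them. Second,
in a book of color $j$, the walls of the chambers of type $j$ cover the book. Any two
of them are joined by a chain of such walls in which consecutive members share a
binding. The same is true for the walls of the chambers of type $0$.

\subsection{Chambers with distant walls.}

The following lemma is a special case of a construction of Bourdon and Kleiner.

\begin{Lem}\label{cold}
For each $p>m$ there is a number $q(p)$ with the following property. Let $W$ be a
chamber of level at least $q(p)$, and let $\xi,\xi'$ be the endpoints of a line in
$X$ that meets the interior of $W$. Then there is a function $u$, belonging to
$A_{p'}(X)$ for all $p'\geq p$, that is constant on the limit set of every wall of
$X$ and satisfies $u(\xi)\neq u(\xi')$.
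\end{Lem}

\begin{proof}
We use the following theorem from \cite{bk}. Let $0<\alpha<1$, and consider a
countable family of closed sets of positive diameter in a bounded metric space.
Suppose that the distance between any two of them is at least a certain multiple,
depending only on $\alpha$, of the smaller diameter. Then any two distinct points that
do not lie in a common member of the family are separated by an $\alpha$-H\"older
function that is constant on every member.

Fix $\alpha\in(m/p,1)$. View $W$ in $\mH^n$, and give $S^m=\bd\mH^n$ the round metric
seen from an interior point $o$ of $W$. By Lemma \ref{apart}, the closed balls behind
the walls of $W$ satisfy the hypothesis once the level is large. If $\xi\in\bd W$,
put $z=\xi$. Otherwise $\xi\in\bd X_S^-$ for some wall $S$ of $W$, and we take $z$ in
the ball behind $S$. Define $z'$ in the same way. Since the sets $X_S^-$ are convex,
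$z$ and $z'$ are distinct and do not lie in a common ball. Let $u_0$ be a H\"older
function as above that separates them.

Take a maximal $1$-separated subset of $W$. For each of its points $x$, let $z_x$ be
the endpoint of a ray in $\mH^n$ from $o$ that passes within distance $2$ of $x$. If
$x$ is within distance $2$ of a wall, choose a ray that crosses this wall. We
interpolate the values $u_0(z_x)$ by a uniformly Lipschitz partition of unity
subordinate to the balls $B(x,2)$. The resulting function $U$ on $W$ is constant on
each wall, and has boundary values $u_0$. Its Lipschitz constant near $x$ is
$O(e^{-\alpha d(o,x)})$, which is $p'$-integrable because $\alpha p'>m$. We extend $U$
to $X$ by composing with the projection onto $W$. The extension is constant on each
$X_S^-$, and its boundary values give the function $u$.
\end{proof}

\subsection{One scale at a time.}

We choose the parameters of Section \ref{gluing} in the following order. All levels
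are taken large enough for Theorem \ref{energy}. First choose $q_0$. Using Lemma
\ref{apart}, choose $q'$ so that distinct hyperplanes of the same color are at least
$\Delta(q_0)$ apart. This determines $L$. Then, for $i=L,L-1,\ldots,1$ in turn, put
$$p_i=\min\{p(q_0),p(q_{i+1}),\ldots,p(q_L)\}$$
and choose $q_i\geq q(p_i)$. Thus $m<p_1\leq\cdots\leq p_L$. None of these choices
depends on $k$.

Let $\mathcal W_i$ be the family of limit sets of the walls of the chambers of types
$1,\ldots,i$, with $\mathcal W_0$ empty. Let $\mathcal A_i$ be the space of functions
in $A_{p_i}(X)$ that are constant on each member of $\mathcal W_{i-1}$. An {\it
$i$-block} is a component of what remains of $X$ when the interiors of the chambers
of types $1,\ldots,i$ are removed. Lemma \ref{components} applies to $i$-blocks.

\begin{Prop}\label{classes}
Let $1\leq i\leq L$. Two distinct points of $\bd X$ are separated by no function in
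$\mathcal A_i$ if and only if they lie in the limit set of a common $i$-block.
\end{Prop}

\begin{proof}
Suppose that the points lie in the limit set of no common $i$-block. Then the line
joining them meets the interior of a chamber of some type $j$ with $1\leq j\leq i$.
Since $p_j\leq p_i$, Lemma \ref{cold} provides a separating function.

Conversely, let $u\in\mathcal A_i$. By the two observations after Lemma
\ref{components}, $u$ is constant on the limit set of each book of color less than
$i$. So $\cE(S)=0$ for every wall $S$ of such a color.

Call a wall {\it active} if its chamber has type $0$ or type greater than $i$. Let
$S_0$ be an active wall, with chamber $W$. For each other wall $S$ of $W$ of color
greater than $i$, we call the walls other than $S$ in the book of $S$ {\it children}
of $S_0$. They are again active. We apply Theorem \ref{energy} to $W$ with exponent
$p_i$, cutting the walls of color $i$. Our choices of $q'$ and $p_i$ permit this, and
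we obtain
$$e(S_0)\leq\sum_{S'\text{ a child of }S_0}e(S').$$
By induction, $e(S_0)$ is at most the total energy of any one generation of its
descendants. All the descendants are distinct, since they lead away from $S_0$ in a
tree. As the sum of $e$ over all walls is finite, $e(S_0)=0$.

By the last statement of Theorem \ref{energy}, $u$ is constant on the limit set of
each chamber in an $i$-block $Y$. By our second observation, the constants agree for
all the chambers of $Y$ incident to a given book, and hence for all the chambers of
$Y$. These chambers cover $Y$, so by the first observation $u$ is constant on $\bd Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{books}]
Let $\phi:\bd X_k\rightarrow\bd X_{k'}$ be the boundary map of a quasi-isometry. We
show by induction that $\phi$ matches the families $\mathcal W_i$ of the two spaces.
If it matches the families $\mathcal W_{i-1}$, then it matches the spaces
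$\mathcal A_i$. By Proposition \ref{classes}, it matches the limit sets of the
$i$-blocks. By Lemma \ref{components}, the frontiers of the complementary components
of these limit sets are exactly the members of $\mathcal W_i$. This completes the
induction.

Two members of $\mathcal W_L$ come from the same book exactly when they are joined by
a chain of members in which consecutive ones intersect. The limit set of a book is
the closure of the union of the members that come from it. So $\phi$ matches the
limit sets of the books.
\end{proof}

\section{Rigidity results.}

\subsection{Quasi-isometries.}

We now prove Theorem \ref{main}. Let $\phi$ be the boundary map of a quasi-isometry
$X_k\rightarrow X_{k'}$. By Theorem \ref{books}, and Lemma \ref{components} applied
to single books, $\phi$ induces a bijection between the walls of the two spaces. This
bijection respects the sets $\bd S$ and $O_S$.

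Call two distinct books {\it adjacent} if they are incident to a common chamber. This
happens exactly when the limit set of no third book separates their limit sets.
Distinct walls $S\subset K$ and $S'\subset K'$ bound the same chamber exactly when the
books $K$ and $K'$ are adjacent, $\bd K'\subset O_S$, and $\bd K\subset O_{S'}$.
Moreover, the limit set of a chamber is the closure of the union of the limit sets of
its walls. It follows that $\phi$ induces a bijection $W\mapsto W'$ between chambers,
with $\phi(\bd W)=\bd W'$.

A {\it Schottky set} is the complement in $S^m$ of at least three disjoint open round
balls. By \cite[Theorem 1.1]{bkm}, a quasisymmetric homeomorphism from a Schottky set
of measure zero onto a Schottky set is the restriction of a M\"obius transformation.
Since chambers are convex and $\phi$ is quasisymmetric, this applies to
$\phi|_{\bd W}$. We obtain isometries $f_W:W\rightarrow W'$ with boundary values
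$\phi$.

Suppose that $W_1$ and $W_2$ share a page. An isometric embedding of $\mH^{n-2}$ in a
CAT$(-1)$ space is determined by its boundary values. So $f_{W_1}$ and $f_{W_2}$ agree
on the bindings of the page. They then agree on the convex hull of the bindings, which
is the whole page. The maps $f_W$ therefore fit together to give a $1$-Lipschitz map
$f:X_k\rightarrow X_{k'}$. The same construction for $\phi^{-1}$ gives its inverse, so
$f$ is an isometry. Comparing cone angles shows that $k=k'$.

The boundary map of $f$ agrees with $\phi$ on a dense set, hence everywhere. Every
point of $X_k$ is uniformly close to the three sides of some ideal triangle. So by
the stability of quasi-geodesics, two quasi-isometries with the same boundary map are
at a distance bounded in terms of their constants. Thus $f$ is at bounded distance
from the given quasi-isometry. It is unique, because an isometry is determined on
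each chamber by its boundary values. \qed

\subsection{Groups and isomorphisms.}

Theorem \ref{main} identifies the quasi-isometry group of $\pi_1(M_k)$ with
$\Isom(X_k)$, and its proof shows that this group permutes the chambers. An isometry
that fixes a chamber pointwise also fixes the chambers sharing a page with it, and so
is the identity. The stabilizer of a chamber $W$ thus embeds in $\Isom(W)$. The latter
group is discrete, since it is a closed subgroup of $\Isom(\mH^n)$ whose identity
component preserves every wall. It contains the stabilizer of $W$ in $\pi_1(M_k)$,
which acts cocompactly on $W$, with finite index. There are finitely many
$\pi_1(M_k)$-orbits of chambers, so $\pi_1(M_k)$ has finite index in $\Isom(X_k)$.

A finitely generated group quasi-isometric to $\pi_1(M_k)$ quasi-acts properly and
coboundedly on $X_k$. We replace each of these quasi-isometries by the isometry at
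uniformly bounded distance from it. The result is a proper cocompact isometric action.
Its kernel is finite, and its image has finite index in $\Isom(X_k)$. This proves
Theorem \ref{qi}. Corollary \ref{pinched} follows by taking $k=2$ and $\rho$ large,
and using the smooth metric of \cite{gt}.

Finally, an isomorphism $\theta$ between finite index subgroups of $\pi_1(M_k)$ and
$\pi_1(M_{k'})$ gives a $\theta$-equivariant quasi-isometry $X_k\rightarrow X_{k'}$.
The isometry close to it is unique, so it is equivariant too, and it descends to the
finite covers. Isometries preserve the singular set, and Theorem \ref{mostow} follows.

\section{Concluding remarks.}

The hypothesis $n\geq4$ entered the analysis in two places: in Liouville's theorem,
and in the inequality (\ref{hardy}) near a binding. It cannot be dropped. In dimension
three the manifolds $M_k$ admit hyperbolic metrics (see \cite{ha}), so their
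quasi-isometry group is that of $\mH^3$.

Our argument needs chambers on widely different scales. When all the chambers have
the same level, Theorem \ref{energy} still applies, but no chamber stands out from the
others and the induction in Section 4 cannot start.

\vskip 5pt
\noindent{\bf Question:} Does $\pi_1(M_k)$ have finite index in its quasi-isometry
group for every branching datum of dimension at least four?
\vskip 5pt

We also used the totally geodesic hypersurface $H$ throughout. Complex hyperbolic
manifolds have no such hypersurfaces, although they do have negatively curved branched
covers.

\vskip 5pt
\noindent{\bf Question:} Is there a branched cover of a closed complex hyperbolic
manifold whose fundamental group has finite index in its quasi-isometry group?

\end{document}
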